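\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Cs}{$C^*$-al\-ge\-bra}
\newcommand{\sh}{$^*$-ho\-mo\-mor\-phism}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\E}{\mathrm{E}}

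\begin{document}

\title{Purely infinite AH- and ASH-algebras and an application to primitive ideal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that a separable, nuclear, $\cO_\infty$-absorbing \Cs{} is an ASH-algebra if and only if it has no simple subquotient and all its ideals satisfy the UCT. If the algebra absorbs $\cO_2$, then the first condition alone makes it an inductive limit of cones over finite dimensional \Cs s. In general, ASH cannot be improved to AH. We also determine the primitive ideal spaces of the purely infinite AH-algebras.

As an application we show that every second countable, locally compact, sober space is the primitive ideal space of a separable nuclear \Cs.
\end{abstract}

\section{Introduction}

\noindent For positive elements $a,b$ in a \Cs{} write $a\precsim b$ if $x_n^*bx_n\to a$ for some sequence $\{x_n\}$. The algebra is \emph{purely infinite}, \cite{KR00}, if it has no characters and if $a\precsim b$ whenever $a$ lies in the ideal generated by $b$. An \emph{ASH-algebra} is an inductive limit of subhomogeneous \Cs s. An \emph{AH-algebra} is an inductive limit of finite direct sums of algebras $C_0(\Omega,M_n)$, with $\Omega$ locally compact. All projections in such limits are finite, so a simple ASH-algebra is never purely infinite.

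R\o rdam discovered in \cite{Ror04} that the two classes nevertheless meet. He exhibited an AH-algebra $\cA_{[0,1]}$ that absorbs the Cuntz algebra $\cO_\infty$ and whose ideal lattice is the interval $[0,1]$. Kirchberg and R\o rdam then proved in \cite{KR05} that a separable, nuclear, $\cO_\infty$-absorbing \Cs{} is an AH-algebra if it is homotopic to zero in an ideal-preserving way. This hypothesis forces the algebra to absorb $\cO_2$. They asked, as part of \cite[Question~1.2]{KR05}, if it suffices that all quotients are projectionless, or equivalently, that there is no simple subquotient.

Two weaker finiteness properties have since been characterized. Gabe showed in \cite{GabAF} that a separable, exact, traceless \Cs{} is AF-embeddable precisely when its primitive ideal space has no non-empty compact open subset. Bosa, Gabe, Sims and White showed in \cite{BGSW} that a separable, nuclear, $\cO_\infty$-absorbing \Cs{} has finite decomposition rank precisely when it has no simple subquotient.

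Our main result, Theorem~\ref{thm:main}, settles when there is an ASH structure:
\begin{quote}
\emph{A separable, nuclear, $\cO_\infty$-absorbing \Cs{} is an ASH-algebra if and only if it has no simple subquotient and all its ideals satisfy the UCT.}
\end{quote}
By the recent preprint \cite{OAI}, a separable nuclear \Cs{} absorbs $\cO_\infty$ as soon as it is purely infinite, so this describes all separable purely infinite ASH-algebras. We do not use \cite{OAI} in the proofs.

The question of Kirchberg and R\o rdam has a positive answer for $\cO_2$-absorbing algebras (Corollary~\ref{cor:O2}). It has a negative answer in general, because there is an $\cO_\infty$-absorbing ASH-algebra that is not AH (Theorem~\ref{thm:notAH}). We do not have an intrinsic description of the AH-algebras among those that fail to absorb $\cO_2$. The UCT condition is redundant in the main theorem if and only if all separable nuclear \Cs s satisfy the UCT. Section~6 also disproves the uniqueness statement for traceless algebras with ideal lattice $[0,1]$ that was suggested in \cite[Section~5]{Ror04}.

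The primitive ideal space of a separable \Cs{} is a \emph{Dini space}: it is second countable, each point has a base of compact neighborhoods, and each irreducible closed set is the closure of a unique point. We prove in Theorem~\ref{thm:CX} that every Dini space without locally closed points belongs to a purely infinite AH-algebra. Taking a crossed product, we deduce in Theorem~\ref{thm:Dini} that every Dini space is the primitive ideal space of a separable nuclear \Cs. This answers \cite[Question~1.1]{KR05}. Bratteli and Elliott, \cite{BE}, treated the spaces with a base of compact open sets. Harnisch and Kirchberg, \cite{HK}, characterized the primitive ideal spaces of separable nuclear \Cs s by means of maps from locally compact Polish spaces, and left it open whether all Dini spaces occur.

Section~2 deals with ideal lattices and Section~3 with $K$-theory. The two constructions are combined in Section~4, where Kirchberg's classification theorem finishes the proof. Throughout, ideals are closed and two-sided, inductive limits are sequential, and the \Cs s under consideration are separable.

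\section{The \Cs s $\cC_X$}

\noindent We recall from \cite{KR00} that pure infiniteness passes to ideals and quotients, that $a\oplus a\precsim a$ for all positive $a$ in a purely infinite \Cs, and that such an algebra is stable if it has no non-zero unital quotient. A \Cs{} has no simple subquotient if and only if its primitive ideal space has no locally closed point. This holds if and only if there is an ideal strictly between any two ideals $I\subsetneq J$.

\begin{proposition}\label{prop:nec}
Let $A$ be a purely infinite ASH-algebra. Then every quotient of $A$ is projectionless, $A$ has no simple subquotient, and all ideals in $A$ satisfy the UCT.
\end{proposition}

\begin{proof}
Ideals and quotients of $A$ are again purely infinite ASH-algebras. A non-zero projection in such an algebra would be both finite and infinite, and every simple purely infinite \Cs{} has a non-zero projection. Inductive limits of type~I algebras satisfy the UCT, \cite{RS}.
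\end{proof}

\noindent Let $X$ be a non-empty Dini space and let $L$ be its lattice of open sets. Write $V\ll U$ if every open cover of $U$ has a finite subfamily that covers $V$. We use the following facts from \cite[Chapters I, III and IV]{CLD}. The lattice $L$ is continuous: each $U$ is the union of the sets $V\ll U$, and $V\ll U$ implies $V\ll W\ll U$ for some $W$. The sets $\{I\mid W\ll I\}$ and $\{I\mid W\nsubseteq I\}$, for $W\in L$, generate the \emph{Lawson topology} on $L$. It is compact and metrizable, and the order relation is closed. Call a map between continuous lattices \emph{admissible} if it preserves all infima and all directed suprema. Such a map is Lawson continuous, and its lower adjoint preserves suprema and $\ll$.

We need two classification results.
\begin{itemize}
\item[(K1)] If $A$ is exact, if $B$ is nuclear and $\cO_\infty$-absorbing, and if $\Psi$ is an admissible map from the ideal lattice of $B$ to that of $A$, then there is a \sh{} $\varphi\colon A\to B$ with $\varphi^{-1}(J)=\Psi(J)$ for all $J$. (Apply \cite[Theorem~6.1]{GabO2} to the lower adjoint of $\Psi$.)
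\item[(K2)] If $A$ and $B$ are nuclear, stable and $\cO_2$-absorbing, then each homeomorphism $\Prim(A)\to\Prim(B)$ is induced by an isomorphism, \cite{Kir}, \cite{GabO2}.
\end{itemize}
Arcs in ideal lattices, as in the next proof, were used by Gabe in \cite{GabAF}. The argument is also related to the finite approximations of ideal lattices in \cite{BGSW}.

\begin{lemma}\label{lm:cube}
Suppose that $X$ has no locally closed point. Then the identity map on $L$ is a uniform limit of maps $\gamma\circ u$, where $u\colon L\to[0,1]^k$ and $\gamma\colon[0,1]^k\to L$ are admissible.
\end{lemma}

\begin{proof}
Fix a countable base for $X$ that is closed under finite unions. For $x\in X$ put $p_x=X\setminus\overline{\{x\}}$, and choose a maximal chain in $L$ from $p_x$ to $X$. The chain is closed under non-empty suprema and infima, and by the assumption on $X$ it is densely ordered. Taking for each basic set the least member of the chain that contains it, we get a countable order dense subset. The chain is therefore isomorphic to $[0,1]$. This gives an admissible map $\gamma_x\colon[0,1]\to L$ with $\gamma_x(0)=p_x$ and $\gamma_x(1)=X$.

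Enumerate the pairs $V'\ll V$ of basic sets. We construct $g_n=\gamma\circ u$ such that
\begin{equation}\label{eq:g}
V\subseteq I\implies V\subseteq g_n(I),\qquad\qquad V\subseteq g_n(I)\implies V'\subseteq I,
\end{equation}
for the first $n$ pairs and all $I\in L$. Let $V_x$ be the intersection of $X$ and those of the $n$ sets $V$ that contain $x$, and choose $V_x'\ll V_x$ containing $x$. There is a non-empty finite set $F\subseteq X$ such that $V'\subseteq\bigcup_{x\in F\cap V}V_x'$ for each of the $n$ pairs. For $x\in F$ choose open sets $W_r$, indexed by the dyadic rationals in $[0,1]$, with $W_0=V_x'$, $W_1=V_x$, and $W_r\ll W_s$ for $r<s$. Put
$$u_x(I)=\sup\{r\mid W_r\subseteq I\},\qquad \sup\emptyset=0.$$
Then $u_x$ is admissible. Moreover, $u_x(I)=1$ if $V_x\subseteq I$, and $V_x'\subseteq I$ if $u_x(I)>0$. The maps $u=(u_x)_{x\in F}$ and $\gamma((t_x)_{x\in F})=\bigcap_{x\in F}\gamma_x(t_x)$ are admissible too.

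Suppose that $V\subseteq I$. If $x\in F\cap V$, then $u_x(I)=1$, and if $x\in F\setminus V$, then $V\subseteq p_x$. Hence $V\subseteq g_n(I)$. Suppose next that $V\subseteq g_n(I)$. For $x\in F\cap V$ we have $V\nsubseteq p_x$, so $u_x(I)>0$ and $V_x'\subseteq I$. This proves \eqref{eq:g}.

By compactness it remains to show that $g_{n_j}(I_j)\to I$ when $I_j\to I$ and $n_j\to\infty$. If $W\ll I$, choose a pair with $W\ll V'\ll V\ll I$. Eventually $V\subseteq I_j$, and so $W\ll g_{n_j}(I_j)$. If $W\nsubseteq I$, choose a pair with $V\subseteq W$ and $V'\nsubseteq I$. Eventually $V'\nsubseteq I_j$, and so $W\nsubseteq g_{n_j}(I_j)$.
\end{proof}

\begin{theorem}\label{thm:CX}
Let $X$ be a non-empty Dini space without locally closed points. There is a stable, $\cO_2$-absorbing \Cs{} $\cC_X$ with $\Prim(\cC_X)\cong X$ that is an inductive limit
$$C_0((0,1],F_1)\to C_0((0,1],F_2)\to C_0((0,1],F_3)\to\cdots\to\cC_X,$$
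where each $F_n$ is finite dimensional.
\end{theorem}

\begin{proof}
We argue as in Brown's approximation theorem for inverse limits, \cite{Bro}. Fix a metric $d$ on $L$. By Lemma~\ref{lm:cube} we can successively choose maps $g_n=\gamma_n\circ u_n$, factoring through $[0,1]^{k_n}$, such that
$$d\big(g_k\cdots g_{n-1}g_n(I),\;g_k\cdots g_{n-1}(I)\big)<2^{-n},\qquad I\in L,\quad k\le n.$$
(For $k=n$ the second composition is the identity map.) The uniform limits $h_k=\lim_n g_k\cdots g_n$ exist. They satisfy $h_k=g_kh_{k+1}$ and $h_k(I)\to I$. Conversely, a sequence $\{I_k\}$ with $I_k=g_k(I_{k+1})$ is Cauchy, and its limit $I$ satisfies $I_k=\lim_n g_k\cdots g_n(I_{n+1})=h_k(I)$. Thus $I\mapsto\{h_k(I)\}$ is a bijection from $L$ onto $\varprojlim(L,g_n)$. Since the order is closed, this map and its inverse preserve the order. Hence
$$L\cong\varprojlim(L,g_n)\cong\varprojlim\big([0,1]^{k_n},u_n\gamma_{n+1}\big).$$

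R\o rdam's algebra $\cA_{[0,1]}$ has ideal lattice $[0,1]$, is an inductive limit of cones over matrix algebras, and absorbs $\cO_2$, \cite{Ror04}, \cite{KR05}. Let $B_n$ be the direct sum of $k_n$ copies of it. By (K1) there are \sh s $\varphi_n\colon B_n\to B_{n+1}$ such that $\varphi_n^{-1}=u_n\gamma_{n+1}$ on ideals. Put $\cC_X=\varinjlim(B_n,\varphi_n)$. The ideals in $\cC_X$ correspond to the sequences of ideals $J_n$ in $B_n$ with $J_n=\varphi_n^{-1}(J_{n+1})$. Its ideal lattice is therefore $L$, and this lattice determines the space $X$.

The limit absorbs $\cO_2$ by \cite{TW}. It has no simple quotient, hence no non-zero unital quotient, so it is stable. Finally, cones over finite dimensional \Cs s are projective, \cite{Lor}. For any class of weakly semiprojective \Cs s, an inductive limit of inductive limits of members of the class is itself an inductive limit of members of the class, \cite{Thi}.
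\end{proof}

\noindent Together with Proposition~\ref{prop:nec} and (K2) this yields:

\begin{corollary}\label{cor:O2}
\begin{enumerate}
\item[\rm(i)] The primitive ideal spaces of the separable purely infinite AH-algebras are precisely the Dini spaces without locally closed points.
\item[\rm(ii)] A separable, nuclear, $\cO_2$-absorbing \Cs{} is an AH-algebra if and only if it has no simple subquotient. In that case it is an inductive limit of cones over finite dimensional \Cs s.
\end{enumerate}
\end{corollary}

\section{Cell algebras}

\noindent Fix a Dini space $X$ and a \Cs{} $A$ \emph{over} $X$. This means that we are given ideals $A(U)$, for $U\subseteq X$ open, with $A(X)=A$, such that $U\mapsto A(U)$ preserves finite infima and all suprema. We approximate the $K$-theory of these ideals by attaching cells. The method is the familiar cellular approximation from stable homotopy theory, but all maps must here be actual \sh s.

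A \emph{filtered algebra} is a \Cs{} $D$ with ideals $D(U)$ that increase with $U$. A \emph{morphism} $D\to E$ is a \sh{} that maps each $D(U)$ into $E(U)$. If $N$ is nuclear, then $N\otimes D$ is filtered by the ideals $N\otimes D(U)$. A homotopy is a morphism $D\to C([0,1])\otimes E$. We write $\simeq$ for homotopy and $[D,E]$ for the set of homotopy classes. Inductive limits are filtered by the limits of the ideals. The mapping cone of a morphism $\varphi\colon D\to E$,
$$\Cone(\varphi)=\{(d,h)\in D\oplus C_0((0,1],E)\mid h(1)=\varphi(d)\},$$
is filtered by the mapping cones of the restrictions $D(U)\to E(U)$.

Put $S=C_0(\R)\cong C_0((0,1))$ and $\Sigma=S\otimes\cK$. A \emph{coefficient algebra} of dimension $d\ge0$ is an algebra isomorphic to $C_0(\R^d)\otimes\cK$. An \emph{equivalence} is a \sh{} between coefficient algebras that induces an isomorphism on $K$-theory. We use two standard facts about unfiltered homotopy classes, see \cite{Ros} for the first and \cite{Seg}, \cite{DN} for the second.
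\begin{itemize}
\item[(H1)] If $Q$ is stable, then the natural map $[\Sigma,Q]\to K_1(Q)$ is bijective.
\item[(H2)] If $N,N'$ are coefficient algebras of dimensions $1\le d\le d'$, with $d'-d$ even, then $[N,N']\to\Hom(K_*(N),K_*(N'))\cong\Z$ is bijective.
\end{itemize}

For a coefficient algebra $N$ and a non-empty open set $V$, the \emph{cell} $N[V]$ is $N$ with the filtration $N[V](U)=N$ if $V\subseteq U$, and $N[V](U)=0$ otherwise. A morphism $N[V]\to Q$ is the same as a \sh{} $N\to Q(V)$. Let $\cV$ be a family of open sets. The \emph{$\cV$-cell algebras} form the smallest class that contains $0$ and the cells $N[V]$, $V\in\cV$, and is closed under isomorphisms and mapping cones. This class is closed under tensoring with $S$ and with coefficient algebras.

An irreducible representation of $\Cone(\varphi)$ factors either through $D$ or through an evaluation $h\mapsto h(t)\in E$ with $0<t<1$. By induction, each $\cV$-cell algebra $R$ therefore has the following properties.
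\begin{itemize}
\item[(C1)] $R$ embeds into $C_0(\Omega,\cK)$ for some locally compact space $\Omega$.
\item[(C2)] Each irreducible representation $\pi$ of $R$ has a non-empty \emph{label} $\lambda(\pi)\in\cV$ such that $\pi(R(U))\ne0$ if and only if $\lambda(\pi)\subseteq U$. Only finitely many labels occur.
\end{itemize}
It follows from (C2) that $R(U\cap U')=R(U)\cap R(U')$, and that $R(U)$ is the sum of the ideals $R(V)$ over the labels $V\subseteq U$.

\begin{lemma}\label{lm:lift}
Let $\{T_m\}$ and $\{E_m\}$ be inductive sequences of filtered algebras, and let $g_m\colon T_m\to E_m$ be morphisms that commute with the connecting maps up to homotopy. Suppose that $\varinjlim K_*(T_m(V))\to\varinjlim K_*(E_m(V))$ is bijective for all $V\in\cV$. Let $f\colon R\to E_1$ be a morphism from a $\cV$-cell algebra, and let $f^{(m)}\colon R\to E_m$ be its composition with the connecting map.

Then there are an index $m$, an equivalence $\iota\colon G\to G'$ between coefficient algebras of even dimension, and a morphism $\kappa\colon G\otimes R\to G'\otimes T_m$ such that $(\id\otimes g_m)\kappa\simeq\iota\otimes f^{(m)}$.
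\end{lemma}

\begin{proof}
Choose an equivalence $\beta\colon\Sigma\to\Sigma'$ with $\Sigma'$ of dimension $3$. Put $P=\Sigma\otimes S$, $P'=\Sigma'\otimes S$ and $b=\beta\otimes\id_S\colon P\to P'$. With exponents denoting tensor powers, set
$$H(D,Q)=\varinjlim_n\;[P^n\otimes D,\;P'^{\,n}\otimes Q],$$
where the connecting maps are $\psi\mapsto b\otimes\psi$. Concatenation in a real coordinate of $P'^{\,n}$ makes $H$ a homotopy invariant bifunctor into abelian groups.

\emph{Step 1. The natural homomorphism $H(N[V],Q)\to\Hom(K_*(N),K_*(Q(V)))$ is bijective.} For large $n$ we can write $P^n\otimes N\cong\Sigma\otimes S^r$ and $P'^{\,n}\otimes Q(V)\cong Q_1\otimes S^r$ with $Q_1$ stable. By (H1), the maps $\alpha\otimes\id_{S^r}$, with $\alpha\colon\Sigma\to Q_1$, realize all homomorphisms on $K$-theory. This proves surjectivity.

Suppose that $\psi\colon G=P^n\otimes N\to P'^{\,n}\otimes Q(V)$ is zero on $K$-theory. Let $\psi_1$ be that one of $\psi$ and $\id_S\otimes\psi$ whose domain $G_1$ has odd dimension. Choose an equivalence $\gamma\colon\Sigma\to G_1$. Then $\psi_1\gamma\simeq0$ by (H1). We can write $\id_{P'^{\,m}}\otimes\psi=\id_{G_2}\otimes\psi_1$, where $G_2$ has dimension at least $4m-1$. For large $m$ the dimension of $G_2\otimes\Sigma$ exceeds that of $P^m\otimes G$. By (H2), the map
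$$b^m\otimes\id_G\colon P^m\otimes G\to P'^{\,m}\otimes G=G_2\otimes G_1$$
then factors up to homotopy through $\id_{G_2}\otimes\gamma$. Hence $b^m\otimes\psi\simeq0$.

\emph{Step 2. Each morphism $\varphi\colon D\to E$ gives an exact sequence, natural in $Q$,}
$$H(E,Q)\to H(D,Q)\to H(\Cone(\varphi),Q)\to H(S\otimes E,Q)\to H(S\otimes D,Q).$$
In the Puppe sequence $S\otimes D\to S\otimes E\to\Cone(\varphi)\to D\to E$, each of the first three maps is, up to homotopy equivalence, the projection from the mapping cone of the next map. The usual homotopies respect the filtrations. It is therefore enough to prove exactness at $H(D,Q)$.

Let $p\colon\Cone(\varphi)\to D$ be the projection, so that $\varphi p\simeq0$. Suppose that $\psi\colon D\to Q$ satisfies $\psi p\simeq0$. Then there is a morphism $h\colon\Cone(\varphi)\to C_0((0,1],Q)$ with $h(c)(1)=\psi p(c)$. It restricts to a morphism $\chi\colon S\otimes E\to S\otimes Q$. For $d\in S\otimes D$ and $r\in[0,1]$, let $c_r\in\Cone(\varphi)$ be the pair consisting of $d(r)$ and the path $s\mapsto\varphi(d(rs))$. Follow the path $h(c_r)$ by the path $s\mapsto\psi(d(r+s-rs))$. As $r$ varies, the resulting loops show that $\id_S\otimes\psi\simeq\chi(\id_S\otimes\varphi)$.

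Apply this with $\id_{P^n}\otimes\varphi$ and $P'^{\,n}\otimes Q$ in the place of $\varphi$ and $Q$. We get $b\otimes\psi\simeq(\beta\otimes\chi)(\id\otimes\varphi)$, so the class of $\psi$ comes from $H(E,Q)$.

\emph{Step 3.} The map $\varinjlim H(S^j\otimes R,T_m)\to\varinjlim H(S^j\otimes R,E_m)$ is bijective for all $j\ge0$. This holds for cells by Step~1, and it passes to mapping cones by Step~2 and the five lemma. Surjectivity for $j=0$ gives the lemma, with $\iota=b^n$ for some $n$.
\end{proof}

\noindent Fix a countable base $\cU$ for $X$ that contains $\emptyset$ and $X$ and is closed under finite unions and intersections. Consider morphisms $f\colon R\to N\otimes A$, where $R$ is a $\cU$-cell algebra and $N$ is a coefficient algebra. A \emph{move} from $f$ to $f'\colon R'\to N'\otimes A$ consists of a morphism $\kappa\colon R\to R'$ and an equivalence $\iota\colon N\to N'$ such that
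$$f'\kappa\simeq(\iota\otimes\id_A)f.$$
Moves can be composed. We call $f$ a \emph{model} if $N$ has even dimension and if $f$ is, up to isomorphism, of the form $\id_\Sigma\otimes f^0$ for some $f^0\colon R^0\to N^0\otimes A$ of the same kind.

Suppose that $f$ is a model, that $G$ is a coefficient algebra, and that we have a move $\id_G\otimes f\to g$. Choose a coefficient algebra $G'$ of dimension $1$ or $2$ such that $G'\otimes G$ has even dimension. Using an equivalence $\Sigma\to G'\otimes G\otimes\Sigma$, we obtain moves
\begin{equation}\label{eq:bott}
f\longrightarrow\id_{G'\otimes G}\otimes f\longrightarrow\id_{G'}\otimes g.
\end{equation}
The last term is a model. The first move induces, up to sign, the Bott isomorphism on the $K$-theory of each ideal.

\begin{lemma}\label{lm:attach}
Let $\cV\subseteq\cU$, let $V\in\cV$, and let $f\colon R\to N\otimes A$ be a model with $R$ a $\cV$-cell algebra. Each of the following can be achieved by a move to a model $f'$ whose domain $R'$ is a $\cV$-cell algebra.
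\begin{enumerate}
\item[\rm(i)] A given $y\in K_j(N\otimes A(V))$ is carried into $f'_*(K_j(R'(V)))$.
\item[\rm(ii)] A given $x\in K_j(R(V))$ with $f_*(x)=0$ is carried to zero in $K_j(R'(V))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V\neq\emptyset$. Let $G$ be a coefficient algebra of dimension $1-j$, so that $K_j(Q)\cong K_1(G\otimes Q)$ for all $Q$.

(i). Represent $y$ by a morphism $\alpha\colon\Sigma[V]\to G\otimes N\otimes A$, using (H1). The algebra $T=(G\otimes R)\oplus\Sigma[V]$ is the mapping cone of the zero morphism $G\otimes R\to\cK[V]$. Put
$$g=\mathrm{diag}(\id_G\otimes f,\alpha)\colon T\to M_2\otimes G\otimes N\otimes A.$$
The inclusion of the first summand and the corner embedding form a move $\id_G\otimes f\to g$. Now use \eqref{eq:bott}.

(ii). Represent $x$ by $\alpha\colon\Sigma[V]\to G\otimes R$. By (H1) there is a homotopy from $(\id_G\otimes f)\alpha$ to zero. Define $g\colon\Cone(\alpha)\to S\otimes G\otimes N\otimes A$ by letting $g(s,h)$ be the path $(\id_G\otimes f)\circ h$, followed by that homotopy applied to $s$. The inclusion $S\otimes G\otimes R\to\Cone(\alpha)$ gives a move $\id_{S\otimes G}\otimes f\to g$, and its composition with $\id_S\otimes\alpha$ is homotopic to zero. Use \eqref{eq:bott} again.
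\end{proof}

\noindent Say that a sequence of models $f_n\colon R_n\to N_n\otimes A$, joined by moves, is \emph{exact at $U$} if
$$\varinjlim K_*(R_n(U))\to\varinjlim K_*(N_n\otimes A(U))$$
is bijective. All groups involved are countable. Applying Lemma~\ref{lm:attach} in turn to every class that arises, we can therefore continue any model on a $\cV$-cell algebra to a sequence of such models that is exact at all $V\in\cV$.

The map $U\mapsto R(U)$ need not preserve unions. The next lemma repairs this for one union at a time.

\begin{lemma}\label{lm:refine}
Let $f\colon R\to N\otimes A$ be a model, and let $\cW\subseteq\cU$ be a non-empty family with union $U\in\cU$. There is a move to a model $f'\colon R'\to N'\otimes A$ such that $R'(U)=\sum_{W\in\cW_0}R'(W)$ for some finite $\cW_0\subseteq\cW$.
\end{lemma}

\begin{proof}
Let $\cV_1$ consist of the sets in $\cU$ that are contained in a member of $\cW$, and put $\cV=\cV_1\cup\{V\in\cU\mid V\nsubseteq U\}$. Starting from the zero model $0\to N\otimes A$, construct models $g_m\colon T_m\to N_m\otimes A$ on $\cV$-cell algebras, forming a sequence that is exact at all $V\in\cV$.

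We claim that the sequence is exact at all $V\in\cU$. For a finite family $F\subseteq\cV_1$ put $T_m\langle F\rangle=\sum_{V\in F}T_m(V)$. Morphisms and homotopies respect these sums. The family $\cV_1$ is closed under intersections, and
$$T_m\langle F\rangle\cap T_m(V')=T_m\langle\{V\cap V'\mid V\in F\}\rangle.$$
The Mayer--Vietoris sequence, the five lemma, and induction on the size of $F$ show that
$$\varinjlim K_*(T_m\langle F\rangle)\to\varinjlim K_*\big(N_m\otimes A(\textstyle\bigcup F)\big)$$
is bijective. Now let $V\in\cU$ be contained in $U$, and let $F$ run through the finite families of subsets of $V$ that belong to $\cV_1$. By (C2), $T_m(V)$ is the directed union of the ideals $T_m\langle F\rangle$. Since $V=\bigcup_{W\in\cW}V\cap W$, the ideal $A(V)$ is the closure of the directed union of the ideals $A(\bigcup F)$. The claim follows by continuity of $K$-theory.

Lemma~\ref{lm:lift}, applied to the family $\cU$, now gives a move $\id_G\otimes f\to\id_{G'}\otimes g_m$. By \eqref{eq:bott} we get a move from $f$ to a model on a $\cV$-cell algebra $R'$. Each of the finitely many labels of $R'$ that is contained in $U$ is contained in a member of $\cW$.
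\end{proof}

\begin{proposition}\label{prop:models}
There is a sequence of models $f_n\colon R_n\to N_n\otimes A$, joined by moves $(\kappa_n,\iota_n)$, such that:
\begin{enumerate}
\item[\rm(i)] the sequence is exact at every open set;
\item[\rm(ii)] for each $n$, each open set $U$, and each open cover $\cW$ of $U$, the image of $R_n(U)$ in some $R_m$ lies in $\sum_{W\in\cW_0}R_m(W)$ for a finite $\cW_0\subseteq\cW$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from a zero model. Alternate the moves from Lemma~\ref{lm:attach}, which ensure exactness at all $V\in\cU$, with moves from Lemma~\ref{lm:refine}. Use the latter infinitely often for each non-empty finite family in $\cU$, and for each family $\{V\in\cU\mid V\ll U'\}$ with $U'\in\cU$.

For an arbitrary open set $U$, both $R_n(U)$ and $A(U)$ are the inductive limits of the corresponding ideals over $\{V\in\cU\mid V\subseteq U\}$. This gives (i).

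To prove (ii), let $U'\in\cU$ be the union of the labels of $R_n$ contained in $U$. Then $R_n(U)=R_n(U')$. At a later stage this ideal is mapped into $R_k(V)$ for some $V\in\cU$ with $V\ll U'$. The set $V$ is the union of a finite family in $\cU$ that refines $\cW$, and that family is treated at a still later stage.
\end{proof}

\section{Purely infinite ASH-algebras}

\noindent We now assume that $X$ is non-empty and has no locally closed point, and we keep the sequence $\{R_n\}$ from Proposition~\ref{prop:models}. By Theorem~\ref{thm:CX} we can write
$$C=\cC_X\otimes\cK=\varinjlim(C_n,\theta_n),$$
where $C_n$ is a finite direct sum of copies of $C_0((0,1],\cK)$. Let $C_n(U)$ be the inverse image of the ideal $C(U)$. We shall mix the two sequences so that the $K$-theory comes from the first and the ideal lattice from the second. The following lemma takes care of the factor $\cK$.

\begin{lemma}\label{lm:ASH}
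Every inductive limit of sub-\Cs s $D_n\subseteq C_0(\Omega_n,\cK)$ is an ASH-algebra.
\end{lemma}

\begin{proof}
Let $\varphi_{n,k}$ be the connecting maps, let $a_k\in D_k$ be strictly positive, and put $e_n=\sum_{k\le n}(\varphi_{n,k}(a_k)-1/n)_+$. As a function on $\Omega_n$, the element $e_n$ has bounded rank. Hence $\overline{e_nD_ne_n}$ is subhomogeneous. Since $\varphi_{n+1,n}(e_n)\le e_{n+1}$, these algebras form a subsystem, and their images have dense union in the limit.
\end{proof}

\noindent If $D$ is one of the algebras $R_n$ or $C_n$, and if $a\in D$, then there is a smallest open set $\mu(a)$ with $a\in D(\mu(a))$. For $R_n$ it is the union of the labels $\lambda(\pi)$ with $\pi(a)\ne0$. For $C_n$ it corresponds to the ideal in $C$ generated by the image of $a$. The maps $\theta_n$ therefore preserve $\mu$, and for positive $c\in C_n$ and $\ep>0$ we have
\begin{equation}\label{eq:mu}
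\mu((c-\ep)_+)\ll\mu(c)=\bigcup_{\delta>0}\mu((c-\delta)_+).
\end{equation}
All the algebras $R_n$ and $C_n$ have $\cK$ as a tensor factor. We use isometries in the multiplier algebra of this factor to form direct sums of elements and of morphisms. Note that $\varphi\oplus0\simeq\varphi$.

\begin{lemma}\label{lm:paths}
\begin{enumerate}
\item[\rm(i)] The identity morphism on $C_n$ is homotopic to zero.
\item[\rm(ii)] Let $D$ be $R_n$ or $C_n$, and let $b\in D$ be positive. Then $\mu(b)$ is covered by open sets $W$ with the following property: there is a \sh{} $\pi\colon D\to C_0((0,1],\cK)$ such that $\pi(b)(1)\ne0$, and such that $\pi(D(U))=0$ unless $W\subseteq U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one summand of $C_n$, and let $h\in C$ be the image of the function $t\mapsto te_{11}$. The quotient $C/C(U)$ is projectionless, so the spectrum of $h$ in that quotient is an interval $[0,s(U)]$. The part of $C_n(U)$ in this summand thus consists of the functions that vanish on $(0,s(U)]$. The maps $c\mapsto c(r\,\cdot)$, $0\le r\le1$, preserve all these ideals. This proves (i).

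For each $t$ with $b(t)\ne0$ in this summand, let $W_t$ be the open set given by the ideal generated by $(h-t)_+$. Then $W_t\subseteq U$ if and only if $s(U)\le t$. Hence $W_t$ has the property in (ii), with $\pi(c)=c(t\,\cdot)$. Let $U$ be the union of these sets over all summands. In each summand the set $\{t\mid b(t)\ne0\}$ is open and contained in $[s(U),1]$, so $b\in C_n(U)$.

Finally, $R_n=C_0(\R,R')$ for a filtered algebra $R'$. Each irreducible representation of $R_n$ is of the form $a\mapsto\pi'(a(t))$. It takes values in the compact operators by (C1), and its label $W$ does not depend on $t$. If it is non-zero on $b$, then $\pi(a)(s)=\pi'(a(t-\log s))$ is as required.
\end{proof}

\noindent Below we often use the same letter for an element of $R_n$ or $C_n$ and its images at later stages of the same sequence. Recall that $\|a-b\|<\ep$ implies $(a-\ep)_+\precsim b$. Recall also that if $a\precsim b$ holds in an inductive limit, with $a,b$ from a finite stage, then $(a-\ep)_+\precsim b$ holds at some later stage.

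\begin{lemma}\label{lm:dom}
Let $D$ be $R_n$ or $C_n$, and let $b\in D$ be positive. Let $\{E_k\}$ be one of the sequences $\{R_k\}$ and $\{C_k\}$, let $e\in E_k(\mu(b))$ be positive, and let $\ep>0$. For all large $l$ there is a morphism $\sigma\colon D\to E_l$ with $(e-\ep)_+\precsim\sigma(b)$ in $E_l$.
\end{lemma}

\begin{proof}
Let $E$ be the limit. The ideal $E(\mu(b))$ lies in the closed sum of the ideals $E(W)$, with $W$ as in Lemma~\ref{lm:paths}(ii). This is clear for $C$, and it follows from Proposition~\ref{prop:models}(ii) in the other case. For large $l$ we can therefore find such sets $W_1,\dots,W_q$, positive elements $e_j\in E_l(W_j)$, and $\delta>0$, with $\|e-\sum_j(e_j-\delta)_+\|<\ep$. Then $(e-\ep)_+\precsim\bigoplus_j(e_j-\delta)_+$.

Let $\pi_j$ be the \sh{} belonging to $W_j$, and put $h_j=\min\{1,e_j/\delta\}$. Let $\sigma_j$ be $\pi_j$ followed by the map
$$C_0((0,1])\otimes\cK\to E_l(W_j)\otimes\cK,\qquad\xi\otimes x\mapsto\xi(h_j)\otimes x.$$
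Then $\sigma_j$ is a morphism into $E_l\otimes\cK\cong E_l$. With $z=(e_j-\delta)_+^{1/2}\otimes1$ we have $z\sigma_j(b)z=(e_j-\delta)_+\otimes\pi_j(b)(1)$. Hence $(e_j-\delta)_+\precsim\sigma_j(b)$, and we can take $\sigma=\bigoplus_j\sigma_j$.
\end{proof}

\begin{proposition}\label{prop:mix}
There are strictly increasing sequences $\{k_n\}$ and $\{l_n\}$, and morphisms $\sigma_n\colon C_{l_n}\to R_{k_{n+1}}$ and $\rho_n\colon R_{k_n}\to C_{l_{n+1}}$, with the following property. Put $D_n=R_{k_n}\oplus C_{l_n}$, and define $\varphi_n\colon D_n\to D_{n+1}$ by
$$\varphi_n(r,c)=\big(\kappa(r)\oplus\sigma_n(c),\;\rho_n(r)\oplus\theta(c)\big),$$
where $\kappa$ and $\theta$ are the connecting maps of the two sequences. Then $B=\varinjlim(D_n,\varphi_n)$ is purely infinite, and $U\mapsto B(U)$ is an order isomorphism onto its ideal lattice.
\end{proposition}

\begin{proof}
For positive $a=(r,c)\in D_n$ put $\mu(a)=\mu(r)\cup\mu(c)$ and $\nu(a)=\mu(c)$. Whatever choices we make,
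\begin{equation}\label{eq:numu}
\nu(a)\subseteq\nu(\varphi_n(a))\subseteq\mu(\varphi_n(a))\subseteq\mu(a).
\end{equation}
Call $a$ \emph{settled} if $\nu(a)=\mu(a)$. Its later images are then settled, with the same value. We describe two ways of choosing the next stage. Both use that, by Proposition~\ref{prop:models}(ii), there are $k>k_n$ and $V\ll\mu(r)$ such that the image of $r$ lies in $R_k(V)$.

\emph{{\rm(A)} Given a positive $a=(r,c)\in D_n$, we can make $\varphi_n(a)$ settled.} The sets $\mu(e)$, for positive $e$ in the ideals $C_l(\mu(r))$, form a directed family with union $\mu(r)$. By \eqref{eq:mu} there are such an $e$ and $\ep>0$ with $V\subseteq\mu((e-\ep)_+)$. Lemma~\ref{lm:dom} gives $l_{n+1}>l_n$ and a morphism $\rho_n$ with $V\subseteq\mu(\rho_n(r))$. Put $k_{n+1}=k$ and $\sigma_n=0$.

\emph{{\rm(B)} Given $\ep>0$ and positive $a=(r,c)$ and $b=(r',c')$ in $D_n$ with $\mu(a)\subseteq\nu(b)$, we can arrange that $(\varphi_n(a)-\ep)_+\precsim\varphi_n(b)$.} Since $V\ll\mu(c')$, there is $\delta>0$ with $V\subseteq\mu((c'-\delta)_+)$. As $C$ is purely infinite and $\mu(c)\subseteq\mu(c')$, we have $c\oplus c'\precsim c'$ in $C$. Choose $l_{n+1}>l_n$ such that
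$$(c-\ep)_+\oplus(c'-\delta)_+\precsim c'\qquad\text{in }C_{l_{n+1}}.$$
Lemma~\ref{lm:dom} gives $k_{n+1}>k$ and a morphism $\sigma\colon C_{l_{n+1}}\to R_{k_{n+1}}$ with $(r-\ep)_+\precsim\sigma((c'-\delta)_+)$. Put $\sigma_n=\sigma\theta$ and $\rho_n=0$. Then
$$(\varphi_n(a)-\ep)_+\precsim\big(\sigma((c'-\delta)_+\oplus(c-\ep)_+),\,(c-\ep)_+\big)\precsim(\sigma(c'),c')\precsim\varphi_n(b).$$

As the construction proceeds, choose countable dense sets $\Gamma_n$ of positive elements in $D_n$. Let them satisfy $\varphi_n(\Gamma_n)\subseteq\Gamma_{n+1}$ and be closed under $a\mapsto(a-\eta)_+$ for rational $\eta>0$. Put $\Gamma=\bigcup_n\Gamma_n$. Arrange that (A) is applied to some later image of each $a\in\Gamma$. For each $a,b\in\Gamma$ and each rational $\ep>0$, reserve infinitely many stages for applying (B) to the images of $a$ and $b$. If the hypothesis of (B) fails at such a stage, take $\sigma_n=0$ and $\rho_n=0$.

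Let $\bar a$ denote the image of $a$ in $B$. For $a\in\Gamma$ let $\Phi(a)$ be the eventual common value of $\nu$ and $\mu$ on the images of $a$. For $a,b\in\Gamma$ and rational $\eta>0$ we have:
\begin{enumerate}
\item[(a)] $\bar a\in B(U)$ if and only if $\Phi(a)\subseteq U$;
\item[(b)] $\Phi((a-\eta)_+)\ll\Phi(a)$;
\item[(c)] $\Phi(a)\subseteq\Phi(b)$ implies $\bar a\precsim\bar b$.
\end{enumerate}
Indeed, (b) is \eqref{eq:mu} at a stage where both elements are settled, and (c) follows from (B). The ``if'' part of (a) is clear. For the converse, let $d\in D_n$ be any positive element with $\bar d\in B(U)$. For each $\ep>0$, some later image of $(d-\ep)_+$ lies in $D_m(U)$, so $\nu((d-\ep)_+)\subseteq U$ by \eqref{eq:numu}. Hence $\nu(d)\subseteq U$ by \eqref{eq:mu}, and (a) follows. Applied to $d=(0,c)$ with $c\in C_{l_n}(U')$, this argument also shows that $B(U')\subseteq B(U)$ implies $U'\subseteq U$.

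For each positive $y\in B$ and each $\ep>0$ there are $b\in\Gamma$ and a rational $\eta>0$ with
\begin{equation}\label{eq:approx}
(y-\ep)_+\precsim(\bar b-\eta)_+,\qquad\bar b\precsim(y-\eta)_+.
\end{equation}
(Take $\eta\le\ep/4$ and $b=(b_0-2\eta)_+$, where $b_0\in\Gamma$ and $\|\bar b_0-y\|<\eta$.) Fix $y$. By \eqref{eq:approx} there are $b_j\in\Gamma$ with $\bar b_1\precsim\bar b_2\precsim\cdots\precsim y$, such that for each $\ep>0$ we have $(y-\ep)_+\precsim\bar b_j$ for some $j$. By (a), the sets $\Phi(b_j)$ increase, and $y\in B(U)$, where $U$ is their union.

Let $x\in B(U)$ be positive and let $\ep>0$. Choose $a\in\Gamma$ and $\eta$ for $x$ as in \eqref{eq:approx}. Then $\Phi(a)\subseteq U$ by (a), so $\Phi((a-\eta)_+)\subseteq\Phi(b_j)$ for some $j$ by (b). Now (c) gives $(x-\ep)_+\precsim\bar b_j\precsim y$. Thus $x\precsim y$ for all positive $x\in B(U)$, and in particular $y$ generates $B(U)$.

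Every ideal in $B$ is generated by one positive element, so $U\mapsto B(U)$ is an order isomorphism onto the ideal lattice. In particular $B$ has no simple quotient, and hence no character. The previous paragraph then shows that $B$ is purely infinite.
\end{proof}

\noindent We use the groups $\E(X;B,A)$ of Dadarlat and Meyer, \cite{DM}, for \Cs s over $X$. An asymptotic morphism $\psi_t\colon B\to A$ defines an element of this group provided that $\mathrm{dist}(\psi_t(b),A(U))\to0$ for all $U$ and all $b\in B(U)$.
\begin{itemize}
\item[(K3)] An element of $\E(X;B,A)$ is invertible if and only if its image in $\E(B(U),A(U))$ is invertible for every open set $U$, \cite{DM}.
\item[(K4)] Nuclear, stable, $\cO_\infty$-absorbing \Cs s $A$ and $B$ with primitive ideal space $X$ are isomorphic if $\E(X;B,A)$ has an invertible element.
\end{itemize}
The last statement is Kirchberg's classification theorem, \cite{Kir}, \cite[Theorem~G]{GabOi}, combined with Gabe's identification of $\E(X)$ with $KK(X)$ for such algebras, \cite{GabLift}.

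\begin{theorem}\label{thm:range}
Let $X$ be a Dini space without locally closed points, and let $A$ be any separable \Cs{} over $X$. There are a stable, $\cO_\infty$-absorbing ASH-algebra $B$ with primitive ideal space $X$, and an element of $\E(X;B,A)$ that induces isomorphisms $K_*(B(U))\to K_*(A(U))$ for all open sets $U$.
\end{theorem}

\begin{proof}
Let $B$ first be the algebra from Proposition~\ref{prop:mix}. It is ASH by (C1) and Lemma~\ref{lm:ASH}. By Lemma~\ref{lm:paths}(i), the projections $p_n\colon D_n\to R_{k_n}$ are homotopy equivalences of filtered algebras, and $p_{n+1}\varphi_n\simeq\kappa p_n$.

Put $N_\infty=\varinjlim(N_n,\iota_n)$. Let $F_n\colon D_n\to N_\infty\otimes A$ be $f_{k_n}p_n$ followed by the canonical map. Then $F_n\simeq F_{n+1}\varphi_n$. By Proposition~\ref{prop:models}(i), the maps $F_n$ induce isomorphisms $K_*(B(U))\to K_*(N_\infty\otimes A(U))$.

As in \cite{Dad}, we join these homotopies. For $a\in D_n$ this gives a path $\psi_t(a)$, $t\ge n$, that runs from $F_m(\varphi_{m,n}(a))$ to $F_{m+1}(\varphi_{m+1,n}(a))$ for $t\in[m,m+1]$. Modulo paths that vanish at infinity, these are compatible \sh s on the algebras $D_n$. They therefore define an asymptotic morphism $B\to N_\infty\otimes A$. It gives an element of $\E(X;B,N_\infty\otimes A)$, because $\psi_t(D_n(U))\subseteq N_\infty\otimes A(U)$. It induces the isomorphisms above, because $\psi_t\simeq F_n$ on $D_n$.

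The algebra $N_\infty$ satisfies the UCT and has the $K$-theory of $\C$. Hence $N_1\to N_\infty$ is a $KK$-equivalence. By (K3) and Bott periodicity, $N_\infty\otimes A$ is $\E(X)$-equivalent to $A$.

Finally, replace $B$ by $B\otimes\cZ\otimes\cK$, where $\cZ$ is the Jiang--Su algebra. The new algebra is ASH, has the same primitive ideal space, and is $\E(X)$-equivalent to $B$ by (K3). It is traceless because $B$ is. A separable, nuclear, traceless, $\cZ$-absorbing \Cs{} absorbs $\cO_\infty$, \cite[Section~5]{RorZ}.
\end{proof}

\begin{theorem}\label{thm:main}
The following are equivalent for a separable, nuclear, $\cO_\infty$-absorbing \Cs{} $A$:
\begin{enumerate}
\item[\rm(i)] $A$ is an ASH-algebra.
\item[\rm(ii)] $A$ has no simple subquotient, and all ideals in $A$ satisfy the UCT.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:nec} shows that (i) implies (ii). Assume (ii). Then $A$ has no non-zero unital quotient, so it is stable. Apply Theorem~\ref{thm:range} with $X=\Prim(A)$. All ideals in $A$ and $B$ satisfy the UCT, so the element obtained there restricts to a $KK$-equivalence on each ideal. It is invertible by (K3), and $A\cong B$ by (K4).
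\end{proof}

\noindent By \cite[Theorem~B]{BGSW}, an algebra as in Theorem~\ref{thm:main} whose ideals satisfy the UCT is therefore ASH if and only if it has finite decomposition rank, and if and only if all its quotients are quasidiagonal.

\section{An application to primitive ideal spaces}

\noindent Let $Y=[-\infty,\infty)$ with the open sets $[-\infty,t)$, $-\infty\le t\le\infty$. This is the primitive ideal space of $\cA_{[0,1]}$. Every neighborhood of a point $t$ contains other points of its closure $[t,\infty)$. Hence $X\times Y$ is a Dini space without locally closed points whenever $X$ is a Dini space.

Kirchberg and R\o rdam used an automorphism of $\cA_{[0,1]}$ to write $\cO_2$-absorbing algebras as crossed products of AH-algebras, \cite{KR05}. With Theorem~\ref{thm:CX} at hand, their idea applies when only the space is given.

\begin{theorem}\label{thm:Dini}
Every Dini space $X$ is the primitive ideal space of a separable nuclear \Cs. The algebra can be taken to be a crossed product of a purely infinite AH-algebra by $\Z$.
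\end{theorem}

\begin{proof}
We may assume that $X$ is non-empty. Put $C=\cC_{X\times Y}$. By (K2) there is an automorphism $\alpha$ of $C$ that induces the homeomorphism $(x,t)\mapsto(x,t+1)$. The invariant open subsets of $X\times Y$ are the sets $U\times Y$, with $U$ open in $X$.

Let $J$ be an ideal in $C\rtimes_\alpha\Z$. The ideal $I=J\cap C$ is invariant, so $\Prim(C/I)=F\times Y$ for a closed set $F\subseteq X$. The subset $F\times\R$ is dense in $F\times Y$ and has no periodic points. The action of $\Z$ on the spectrum of $C/I$ is therefore topologically free. By \cite[Theorem~1]{AS}, every non-zero ideal in $(C/I)\rtimes\Z$ meets $C/I$ non-trivially. Hence $J=I\rtimes\Z$.

The ideal lattice of the separable nuclear \Cs{} $C\rtimes_\alpha\Z$ is thus the lattice of open subsets of $X$, and this lattice determines $X$.
\end{proof}

\section{An ASH-algebra that is not an AH-algebra}

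\noindent It was suggested in \cite[Section~5]{Ror04} that a separable, nuclear, traceless \Cs{} with ideal lattice $[0,1]$ should absorb $\cO_2$. Such an algebra can in fact have any $K$-theory.

\begin{proposition}\label{prop:interval}
For all countable abelian groups $G_0$ and $G_1$ there is a stable, $\cO_\infty$-absorbing ASH-algebra with ideal lattice $[0,1]$ and with $K$-groups $G_0$ and $G_1$.
\end{proposition}

\begin{proof}
Take a separable \Cs{} $A$ with these $K$-groups. Put $A(U)=A$ for all non-empty open sets $U\subseteq Y$, and apply Theorem~\ref{thm:range}.
\end{proof}

\noindent Let $\cB$ be such an algebra with $G_0=\Z$ and $G_1=0$. It is $KK$-equivalent to $\C$. For any separable nuclear $D$, the algebra $D\otimes\cB$ absorbs $\cO_\infty$, has no simple subquotient, and is $KK$-equivalent to $D$. The UCT condition can therefore be removed from Theorem~\ref{thm:main} if and only if all separable nuclear \Cs s satisfy the UCT.

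We end by showing that ASH cannot be replaced by AH. (For $K$-theoretic obstructions to an AH structure in real rank zero, see \cite{DE}.) The rational $K$-theory of a commutative algebra is graded by cohomological degree, and boundary maps raise the degree by one. We contradict this with a closed loop of isomorphisms that contains exactly one boundary map.

\begin{theorem}\label{thm:notAH}
There is a separable, stable, $\cO_\infty$-absorbing ASH-algebra that is not an AH-algebra.
\end{theorem}

\begin{proof}
Put $F=(C_0(\R)\oplus C_0(\R^2))\otimes\cK$ and $Q=C_0((0,1],F)$. Let $q\colon Q\to F$ be evaluation at $1$, with kernel
$$I\cong(C_0(\R^2)\oplus C_0(\R^3))\otimes\cK.$$
By (H2) there is a \sh{} $\gamma\colon F\to I$ that induces an isomorphism on $K$-theory. Put
$$E=\{e\in C([0,3],Q)\mid e(3)=\gamma q(e(0))\},\qquad B=E\otimes\cB.$$
Then $B$ is stable and $\cO_\infty$-absorbing, and it is ASH by Lemma~\ref{lm:ASH}.

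For a closed set $Z\subseteq[0,3]$ consider the ideals $J_Z=\{e\mid e(Z)=0\}$ and $J_Z'=\{e\mid e(Z)\subseteq I\}$ in $E$. Form the subquotients
\begin{align*}
E_0&=E/J'_{\{1\}}\cong F, & E_1&=J'_{\{1\}}/J_{\{1\}}\cong I,\\
E_2&=J'_{[1,2]}/J_{[1,2]}\cong C([1,2],I), & E_3&=J'_{\{2\}}/J_{\{2\}}\cong I,
\end{align*}
and
$$E_4=J'_{[2,3]}/(J'_{[0,1]}\cap J_{[2,3]})\cong\{(g,h)\in C([0,1],F)\oplus C([2,3],I)\mid h(3)=\gamma(g(0))\}.$$
Put $V_j=K_*(E_j\otimes\cB)\otimes\Q$. We have maps
\begin{equation}\label{eq:loop}
V_0\xrightarrow{\ \partial\ }V_1\longleftarrow V_2\longrightarrow V_3\longleftarrow V_4\longrightarrow V_0.
\end{equation}
Here $\partial$ is the boundary map, and the other four are induced by inclusions of the ideals that define the subquotients.

All five maps are isomorphisms. For $\partial$ this holds because $E/J_{\{1\}}\cong Q$ is contractible. The evaluations $E_2\to E_1$, $E_2\to E_3$ and $E_4\to E_0$ are homotopy equivalences. The evaluation $E_4\to E_3$ is homotopic to $E_4\to E_0$ followed by $\gamma$. Let $T$ be the automorphism of $V_0\cong\Q^2$ obtained by going around \eqref{eq:loop}. Choose a basis $x_1,x_2$ of $V_0$, and write $Tx_i=\sum_lt_{il}x_l$.

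Suppose that $B=\varinjlim D_n$, where each $D_n$ is a finite direct sum of algebras $C_0(\Omega,M_k)$. Taking inverse images in $D_n$ of the ideals above, we obtain diagrams of the form \eqref{eq:loop}, with terms $V_j^{(n)}$, whose limit is \eqref{eq:loop}. The Chern character identifies $V_j^{(n)}$ with $\bigoplus_{d\ge0}H_c^d(\Omega_j;\Q)$ for a locally closed subset $\Omega_j$ of the spectrum of $D_n$, cf.\ \cite[Chapter~V]{Kar}. In this grading $\partial$ has degree one, and the other four maps have degree zero.

Transport $x_1$ and $x_2$ around \eqref{eq:loop}. For large $n$, the resulting finitely many elements and the relations between them lift to stage $n$. That is, there are $z_{i,j}\in V_j^{(n)}$ such that $z_{i,0}$ lifts $x_i$ and
$$z_{i,0}\overset{\partial}{\mapsto}z_{i,1},\quad z_{i,2}\mapsto z_{i,1},\quad z_{i,2}\mapsto z_{i,3},\quad z_{i,4}\mapsto z_{i,3},\quad z_{i,4}\mapsto\sum_lt_{il}z_{l,0}.$$
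Let $x_i(d)\in V_0$ be the image of the degree $d$ component of $z_{i,0}$. Take homogeneous components in these relations and pass to the limit. This gives
$$Tx_i(d)=\sum_lt_{il}\,x_l(d+1),\qquad d\in\Z.$$
The matrix $(t_{il})$ is invertible, and $x_i(d)=0$ for $d<0$. By induction $x_i(d)=0$ for all $d$. This contradicts $x_i=\sum_dx_i(d)$.
\end{proof}

\noindent All quotients of the algebra $B$ above are projectionless, by Proposition~\ref{prop:nec}. The conditions listed in \cite[Question~1.2]{KR05} are therefore not equivalent.

\end{document}
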